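\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\al}{\alpha}
\newcommand{\vep}{\varepsilon}
\newcommand{\vfi}{\varphi}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\Var}{Var}

\title{Self-similar mean field games and the lower tail\\ of the stochastic heat equation}
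\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact logarithmic asymptotics of the lower tail, and of the high negative moments, of the multiplicative stochastic heat equation in every space dimension. The noise is white in time, and its spatial covariance is nonnegative, of short or long range. In particular, we prove the $5/2$ law predicted for the KPZ equation with flat initial data, with the constant $8\sqrt2/(15\pi)$, and we identify the fluctuation of the noise that produces it. We show that the negative moments are governed by a mean field game with a long time horizon, and we compute the value of this game through a continuous rescaling. The game has a critical exponent, which separates three forms of the tail. For short range noise, the decay rates are $s^{5/2}$ in dimension one, $s^3/\log^2s$ in dimension two, and $s^3$ in higher dimensions. No exact solvability is used. The same results for the tail and the moments are obtained for narrow wedge data, where the game is a planning problem.
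\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the probability that the solution of the stochastic heat equation
\begin{equation}\tag{SHE}\label{she}
\partial_tZ=\tfrac12\Delta Z+Z\xi,\qquad (t,x)\in(0,\infty)\times\R^d,
\end{equation}
is very small. The product is understood in the It\^o sense, and $\xi$ is a centered Gaussian noise with covariance $\delta(t-t')\gamma(x-x')$, where $\gamma\ge0$. We consider either the flat initial condition
\begin{equation}\tag{F}\label{flat} Z(0,\cdot)=1,\end{equation}
or the narrow wedge initial condition
\begin{equation}\tag{W}\label{wedge} Z(0,\cdot)=\delta_0.\end{equation}

The function $\log Z$ is the Hopf--Cole solution of the Kardar--Parisi--Zhang (KPZ) equation. It is also the free energy of a Brownian polymer in the environment $\xi$. Its two tails are of a different nature. One favorable path is enough to make $Z$ large, whereas $Z$ is small only if every path is penalized. The upper tail can be read from the integer moments of $Z$, and its sharp asymptotics are known for a broad class of noises \cite{XChen}. There is no comparable formula for the negative moments.

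The study of $\PP(\log Z(t,0)\le-s)$ goes back to Mueller's proof of strict positivity \cite{Mueller} for space-time white noise in $d=1$. Mueller and Nualart \cite{MN} proved that all negative moments are finite, and Moreno Flores \cite{MF} obtained the upper bound $Ce^{-cs^2}$. For spatially correlated noise, upper bounds were proved by Chen and Huang \cite{CH} and by Hu and L\^e \cite{HL}, the latter again of Gaussian type. For lattice polymers, the order of the lower deviations is known to depend on the dimension \cite{CGM}.

In physics, the optimal fluctuation method predicts a faster decay. Kolokolov and Korshunov \cite{KK08,KK09}, who also gave scaling predictions in general dimension, and Meerson, Katzav, and Vilenkin \cite{MKV} argued that the most likely noise is described by an inviscid gas with negative pressure. For white noise in $d=1$ and flat data, this leads to
\begin{equation}\label{prediction}
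-\log\PP(\log Z(t,0)\le-s)\sim\frac{8\sqrt2}{15\pi}\,\frac{s^{5/2}}{\sqrt t},\qquad s\to\infty.
\end{equation}
For the narrow wedge, the predicted constant is half as large \cite{KMS}. That case is exactly solvable, and the prediction was proved by Corwin and Ghosal \cite{CG1}; finer results are due to Tsai \cite{Tsai} and to Cafasso and Claeys \cite{CC}. For other data, including \eqref{flat}, an upper bound with the exponent $5/2$ and a non-sharp constant was deduced in \cite{CG2}. Lin and Tsai \cite{LT} justified the optimal fluctuation method as $t\to0$, and derived the narrow wedge constant from it in the iterated limit $t\to0$, $s\to\infty$. To our knowledge, \eqref{prediction} has remained unproved, and for correlated noise even the exponent was not established, in any dimension.

We settle these questions for covariances that either have finite mass $g$, in which case we set $\beta=d$ and $\gamma_\infty=\delta_0$, or behave at infinity like $g|x|^{-\beta}$ with $0<\beta<d$, in which case we set $\gamma_\infty=|x|^{-\beta}$. The precise assumptions are \eqref{local} and \eqref{tail} below. They allow white noise in $d=1$, the Riesz kernels with $\beta<\min(2,d)$, and mollified white noise in any dimension. We write
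\[
I(m)=\iint\gamma(x-x')\,dm(x)\,dm(x'),
\]
and we define $I_\infty$ in the same way from $\gamma_\infty$. The relevant constants for $\beta\le2$ are
\begin{equation}\label{constants}
\Lambda=\inf\Big\{I_\infty(\mu):\mu\in\mathcal P(\R^d),\ \int|y|^2d\mu=1\Big\},\qquad K=g\Lambda,\qquad b=\int_0^1\frac{dx}{\sqrt{x^{-\beta}-1}}.
\end{equation}
For a random absolutely continuous path $A$ in $\R^d$ with $A_0=0$, we also set
\begin{equation}\label{cost}
\cJ_T(A)=\frac12\int_0^T\Big(E|\dot A_r|^2+I(\law A_r)\Big)dr,\qquad V_\infty=\inf_A\cJ_\infty(A).
\end{equation}
We will see that $0<V_\infty<\infty$ when $\beta>2$. Our main result is the following.

\begin{thm}\label{thm:tail}
Assume \eqref{local} and \eqref{tail}, fix $t_0>0$, and let $Z$ solve \eqref{she}--\eqref{flat}. Then, as $s/t\to\infty$, uniformly in $t\ge t_0$,
\begin{equation}\label{tail result}
-\log\PP(\log Z(t,0)\le-s)\sim
\begin{cases}
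\displaystyle\frac{2}{(4+\beta)Kb^{\beta}}\Big(\frac{4-2\beta}{4+\beta}\Big)^{1+\frac\beta2}\,\frac{s^{2+\beta/2}}{t^{1-\beta/2}} & \beta<2,\\[3mm]
\displaystyle\frac{16}{27K}\,\frac{s^3}{\log^2(st)} & \beta=2,\\[3mm]
\displaystyle\frac{4}{27V_\infty^2}\,s^3 & \beta>2.
\end{cases}
\end{equation}
For \eqref{she}--\eqref{wedge}, the same holds with the right hand side multiplied by $2^{-\min(\beta,2)}$.
\end{thm}

The flat case is proved in Section \ref{sec:main}, and the narrow wedge case in Section \ref{sec:wedge}.

\begin{rem}
Suppose that $\gamma$ has finite mass $g$. By Remark \ref{rem:profile}, the right hand side of \eqref{tail result} equals
\[
\frac{8\sqrt2}{15\pi g}\,\frac{s^{5/2}}{\sqrt t}\quad\text{if }d=1,\qquad\qquad\frac{4\pi}{3g}\,\frac{s^3}{\log^2(st)}\quad\text{if }d=2.
\]
Thus \eqref{prediction} holds, and it is universal among short range noises. The case $d=1$, $\gamma=\delta_0$ with data \eqref{wedge} is not new. There, Theorem \ref{thm:tail} returns the constant $4\sqrt2/(15\pi)$ of \cite{CG1}, by an independent method.
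\end{rem}

\begin{rem}
By the comparison principle \cite{CH}, \eqref{tail result} holds for every initial datum that lies between two positive constants.
\end{rem}

Theorem \ref{thm:tail} is deduced from the asymptotics of the negative moments. Let
\begin{equation}\label{V def}
\al=\frac2{2+\beta},\qquad
V(T)=\begin{cases}aT^{2\al-1}&\beta<2,\\ \frac12\sqrt K\log T&\beta=2,\\ V_\infty&\beta>2,\end{cases}
\qquad a=\frac{2+\beta}{2(2-\beta)}K^\al b^{2-2\al}.
\end{equation}

\begin{thm}\label{thm:moments}
Under the assumptions of Theorem \ref{thm:tail}, let $\Psi(n,t)=n^{3/2}V(t\sqrt n)$, for real $n>0$. Then, as $\Psi(n,t)/(nt)\to\infty$, uniformly in $t\ge t_0$,
\[
\log\EE Z(t,0)^{-n}\sim\Psi(n,t)\ \text{ for \eqref{flat}},\qquad
\log\EE Z(t,0)^{-n}\sim2\Psi(n,t/2)\ \text{ for \eqref{wedge}}.
\]
In particular, this holds as $n\to\infty$ with $t$ fixed.
\end{thm}

One may also ask how the noise realizes the rare event. When $\beta<2$, it takes a deterministic self-similar shape. Let $M$ be the minimizer in \eqref{constants}, and let $\ell_1$ be the increasing solution on $[0,1]$ of $\ddot\ell=-\frac{\beta K}{2}\ell^{-1-\beta}$ with $\ell(0)=0$ and $\dot\ell(1)=0$.

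\begin{thm}\label{thm:shape}
Under the assumptions of Theorem \ref{thm:tail}, let $\beta<2$, and let $Z$ solve \eqref{she}--\eqref{flat}. Set
\[
\lambda^2=\frac{st}{(1+\al)a},\qquad \xi^*(\sigma,y)=\frac{t^2}{\lambda^2}\,\xi\big(t(1-\sigma),\lambda y\big),\qquad U(\sigma,y)=\frac{g}{\ell_1(\sigma)^{\beta}}\,(\gamma_\infty*M)\Big(\frac y{\ell_1(\sigma)}\Big).
\]
Then, for every $\vfi\in C_c^\infty((0,1)\times\R^d)$ and $\vep>0$, as $s/t\to\infty$ with $t\ge t_0$,
\[
\PP\Big(\Big|\iint(\xi^*+U)\vfi\,dy\,d\sigma\Big|>\vep\ \Big|\ \log Z(t,0)\le-s\Big)\to0.
\]
\end{thm}

For white noise, $U(\sigma,\cdot)$ is a truncated inverted parabola of varying width. This is the optimal fluctuation predicted in \cite{KK09,MKV}.

Let us describe the proof. We show that $n^{-3/2}\log\EE Z^{-n}$ is asymptotic to the value of the control problem whose optimality system is the mean field game \cite{LL}
\begin{equation}\tag{MFG}\label{mfg}
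\begin{cases}
-u_r-\frac\nu2\Delta u+\frac12|\nabla u|^2=\gamma*m&\text{in }\R^d\times(0,T),\\
m_r-\frac\nu2\Delta m-\operatorname{div}(m\nabla u)=0&\text{in }\R^d\times(0,T),\\
m(\cdot,0)=\delta_0,\quad u(\cdot,T)=0,
\end{cases}
\qquad T=t\sqrt n,\quad\nu=\frac1{\sqrt n}.
\end{equation}
Even for fixed $t$, the lower tail is therefore a question about a first-order game with a long horizon.

For the local coupling $m^\theta$ on the line, self-similar solutions of such games were studied by Cardaliaguet, Munoz, and Porretta \cite{CMP}, and Munoz \cite{Munoz} proved that they describe the intermediate asymptotics of general solutions. His idea is to rescale the population continuously in time, so that the self-similar solution becomes stationary, and to follow a Lyapunov functional made of the rescaled kinetic energy and a confined interaction energy. The behavior of this functional changes at $\theta=2$. We adopt this idea, with $\beta$ in the role of $\theta$. Since we need the cost of an arbitrary competitor, and not the evolution of a solution, the two parts of his functional appear here as a sum instead of a difference (see Remark \ref{rem:lyap}). The three cases of \eqref{tail result} correspond to the three ranges of \cite{Munoz}. For $\beta<2$, the cost is paid at times of order $T$. For $\beta=2$, each dyadic scale of time contributes the same amount. For $\beta>2$, the infinite horizon game has a finite value.

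The main difficulty is to bound $\EE Z^{-n}$ from above by the cost of the game. Jensen's inequality on path space loses the It\^o correction $t\gamma(0)/2$, which is infinite for singular noise. We apply it only to the positions of the polymer at finitely many times. This bounds $\log Z$ from below by a convex function of the noise, whose variance is at most the interaction energy of the game, up to a factor close to one. We then use the fact that the lower deviations of a convex function of Gaussian variables are controlled by its variance. This consequence of Ehrhard's inequality \cite{Ehrhard} was discovered by Paouris and Valettas \cite{PV}, and its sharp form is due to W.-K. Chen \cite{WKChen}.

Section \ref{sec:prelim} contains the assumptions and the Gaussian tools. Section \ref{sec:game} is devoted to the game, and Section \ref{sec:estimates} compares it with the negative moments. The theorems are proved for flat data in Section \ref{sec:main}, and Section \ref{sec:wedge} treats the narrow wedge.

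\subsection*{Deviations of order $t$}
Because Theorem \ref{thm:tail} is uniform in $t$, it also gives the speed of the lower large deviations of the free energy. For each sufficiently large $z$, the quantity $-\log\PP(\log Z(t,0)\le-zt)$ is comparable, as $t\to\infty$, to $t^{1+\beta}$, $t^3/\log^2t$, or $t^3$, in the three respective cases. We do not identify the rate function at finite $z$. The condition $s/t\to\infty$ cannot be dropped from the theorem, since in the solvable case the rate function is not a pure power of $z$ \cite{Tsai}.

\section{Assumptions and preliminary results}\label{sec:prelim}
Throughout, $\gamma$ is a nonnegative, even, nonnegative definite Radon measure on $\R^d$. We assume that, for some $\beta_0<2$ and $C_0>0$,
\begin{equation}\label{local}
\gamma(\{|x|\le\rho\})\le C_0\rho^{d-\beta_0},\qquad0<\rho\le1.
\end{equation}
Increasing $\beta_0$ if necessary, we take $\beta_0\in[1,2)$. We also assume that, for some $g\in(0,\infty)$, one of the following holds:
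\begin{equation}\label{tail}
\begin{cases}
\gamma(\R^d)=g,\text{ and }\beta=d;\\
\gamma\text{ has a density outside of a ball, with }\lim_{|x|\to\infty}|x|^\beta\gamma(x)=g\text{ and }0<\beta<d.
\end{cases}
\end{equation}
In both cases, the rescaled measures $\gamma^\ell(S)=\ell^{\beta-d}\gamma(\ell S)$, $\ell\ge1$, give uniformly bounded mass to all unit balls, and
\begin{equation}\label{vague}
\gamma^\ell\to g\gamma_\infty\quad\text{vaguely, as }\ell\to\infty.
\end{equation}
The symbols $\PP,\EE$ refer to the noise, and $E$ denotes an average over paths. We write $p_\sigma$ for the Gaussian density with covariance $\sigma\,\mathrm{Id}$, and $H(Q|P)$ for the relative entropy. Constants $c,C$ may depend on $\gamma$, $d$, and $t_0$.

The energy of a finite signed measure is rigorously defined by $I(m)=\int|\hat m|^2d\hat\gamma\in[0,\infty]$. Here the spectral measure $\hat\gamma$ is normalized so that $I(f)=\int f*\tilde f\,d\gamma$ for Schwartz functions $f$, where $\tilde f(x)=f(-x)$. On probability measures, $I$ is convex and weakly lower semicontinuous, and
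\begin{equation}\label{I props}
I(m*m')\le I(m),\qquad I(m*p_\vep)=\int m*\tilde m*p_{2\vep}\,d\gamma\ \uparrow\ I(m)\quad\text{as }\vep\downarrow0.
\end{equation}
The quantity $I(m*p_\vep)$ is positive and jointly continuous in $m$ and $\vep>0$. Hence $I$ has a positive lower bound on each set $\{\int|x|^2dm\le C\}$. The same facts hold for $I_\infty$, and for the energy $I^\ell$ associated with $\gamma^\ell$. If $Y$ has law $\mu$, then $I(\law \ell Y)=\ell^{-\beta}I^\ell(\mu)$. Finally, summing \eqref{local} and \eqref{tail} over annuli gives
\begin{equation}\label{gauss energy}
I(p_{\ell^2})\le C\ell^{-\beta_0}\quad\text{for }\ell\le1,\qquad I(p_{\ell^2})\le C\ell^{-\beta}\quad\text{for }\ell\ge1.
\end{equation}
In particular, $\kappa(\tau):=\int_0^\tau I(p_\sigma)\,d\sigma\le C\tau^{1-\beta_0/2}$ for $\tau\le1$. The finiteness of $\kappa$ is Dalang's condition. It guarantees that \eqref{she} has a unique mild solution for both initial conditions, given by its Wiener chaos expansion \cite{Dalang,CH,HHNT}.

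Given $t>0$, let $\cH$ be the Hilbert space generated by $C_c^\infty((0,t)\times\R^d)$ and the seminorm $\|f\|^2=\int_0^tI(f(\sigma,\cdot))\,d\sigma$. The time-reversed noise
\[
W(f)=\iint f(\sigma,x)\,\xi(t-\sigma,x)\,dx\,d\sigma
\]
is a centered Gaussian process on $\cH$, with $\EE W(f)^2=\|f\|^2$. From now on, $Z$ stands for $Z(t,0)$.

We will work first with the \emph{mollified noise} $\xi*p_\vep$, where the convolution is in space. Its covariance $\gamma*p_{2\vep}$ is nonnegative, smooth and bounded, and its energy is $I(\,\cdot*p_\vep)\le I$. Mollification multiplies the spatial Fourier transform of each chaos kernel by a factor in $[0,1]$ which tends to $1$. By dominated convergence, the corresponding solutions satisfy
\begin{equation}\label{approx}
Z_\vep\to Z\quad\text{in }L^2(\PP),\text{ as }\vep\to0.
\end{equation}
For mollified noise we drop $\vep$ from the notation. Each continuous path $B$ then defines an element $\delta_B:\sigma\mapsto\delta_{B_\sigma}$ of $\cH$, with $\langle\delta_B,\delta_{B'}\rangle=\int_0^t\gamma(B_\sigma-B'_\sigma)\,d\sigma$. For flat data, the Feynman--Kac formula \cite{BC,HHNT} reads
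\begin{equation}\label{FK}
Z=E\exp\Big(W(\delta_B)-\frac t2\gamma(0)\Big),
\end{equation}
where $B$ is a standard Brownian motion started at $0$. We denote its law by $P$.

Next, we state the form of the inequalities of \cite{PV,WKChen} that we need, and include its short derivation from Ehrhard's inequality.

\begin{defn}
A random variable is \emph{convex} if it is a limit in $L^2(\PP)$ of finite convex functions of finitely many independent standard Gaussian variables.
\end{defn}

\begin{lem}\label{lem:convex}
Let $F$ be a convex random variable.
\begin{enumerate}
\item If $\Var F\le S^2$ with $S\geq 0$, then $\log\EE e^{-F}\le-\EE F+\frac12(S+2)^2$.
\item If $\PP(|F|\ge1)<1/10$, then $\EE e^{-4F}$ is bounded by a universal constant.
\end{enumerate}
\end{lem}
\begin{proof}
By Fatou's lemma, it is enough to treat a convex function of finitely many variables. Let $\Phi$ be the distribution function of a standard Gaussian variable $G$. Ehrhard's inequality \cite{Ehrhard} states that $\Phi^{-1}$ of the Gaussian measure is concave under Minkowski combinations of convex sets. Applied to the sublevel sets of $F$, it shows that $x\mapsto\Phi^{-1}(\PP(F\le x))$ is concave. Its generalized inverse $\phi:\R\to\R$ is therefore convex and nondecreasing, and $F$ has the law of $\phi(G)$.

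We average the inequality $\phi(z)\ge\phi(G)+\phi'(G)(z-G)$ and integrate by parts, to get
\[
\phi(z)\ge\EE F+z\,\EE[G\phi(G)]-\EE[(G^2-1)\phi(G)],\qquad z\in\R.
\]
The last two expectations are at most $S$ and $\sqrt2S$ in absolute value. Hence $\log\EE e^{-F}\le-\EE F+\sqrt2S+S^2/2$, which proves the first claim. Under the second assumption, $\phi(0)$ and $\phi(1)$ belong to $[-1,1]$, because $\Phi(1)<9/10$. Monotonicity and convexity then give $\phi(z)\ge-1-2|z|$.
\end{proof}

\section{Long horizon asymptotics of the mean field game}\label{sec:game}
Let $P^\nu$ be the law of $\sqrt\nu B$ on $[0,T]$, and let $Q_r$ denote the marginal at time $r$ of a path measure $Q$. The value of the control problem behind \eqref{mfg} is
\begin{equation}\label{value}
\cV(T,\nu)=\inf_Q\Big\{\nu H(Q|P^\nu)+\frac12\int_0^TI(Q_r)\,dr\Big\}.
\end{equation}
We only use this variational formulation. By F\"ollmer's theorem \cite{Follmer}, if $H(Q|P^\nu)<\infty$, then under $Q$ the canonical process can be written as
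\begin{equation}\label{follmer}
X=A+\sqrt\nu B,\qquad A_0=0,\qquad\frac12E\int_0^T|\dot A_r|^2dr=\nu H(Q|P^\nu),
\end{equation}
where $B$ is a standard Brownian motion and $A$ is absolutely continuous. Thus \eqref{cost} is the first-order version of \eqref{value}. We say that a path is \emph{$\delta$-polygonal} if it is affine on each interval $[(1+\delta)^j,(1+\delta)^{j+1}]$, $j\in\mathbb Z$. This section is devoted to the following statement.

\begin{prop}\label{prop:game}
Assume \eqref{local} and \eqref{tail}. If $\beta>2$, then $0<V_\infty<\infty$. For every $\beta$, the following holds:
\begin{enumerate}
\item $\liminf\cV(T,\nu)/V(T)\ge1$, as $T\to\infty$ and $\nu\to0$ in any manner.
\item For each $\eta\in(0,1)$ there is $\delta\in(0,\eta]$ such that, for all large $T$, some random $\delta$-polygonal path $A$ with $A_0=0$ satisfies $\cJ_T(A)\le(1+C\eta)V(T)$.
\end{enumerate}
\end{prop}

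\subsection{The continuous rescaling and the stationary profile}
In this subsection $\beta\le2$. We will rescale space by a concave, nondecreasing solution $\ell=\ell_T$ of
\begin{equation}\label{kepler}
\ddot\ell=-\frac{\beta K}2\ell^{-1-\beta}\quad\text{on }(0,T],\qquad\ell(0)=0.
\end{equation}
Note that $0<\Lambda<\infty$, by the properties of $I_\infty$ listed in Section \ref{sec:prelim}.

\begin{defn}
If $\beta=2$, we set $\ell(r)=(4K)^{1/4}\sqrt r$. If $\beta<2$, we define $\ell$ on $[0,T]$ by
\[
r=\int_0^{\ell(r)}\frac{dx}{\sqrt{K(x^{-\beta}-L^{-\beta})}},\qquad L=\Big(\frac{\sqrt K\,T}b\Big)^{\al}.
\]
The \emph{continuous rescaling} of a path $A$ is the path $Y_r=A_r/\ell(r)$.
\end{defn}

For $\beta<2$, we have $\ell(T)=L$ and $\dot\ell(T)=0$, in accordance with the free terminal condition. Moreover, $\ell_T(r)=T^\al\ell_1(r/T)$.

\begin{lem}\label{lem:rescale}
Uniformly in $T\ge1$, we have $cr^\al\le\ell(r)\le Cr^\al$ on $[0,T]$, and
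\begin{equation}\label{ell cost}
\frac12\int_1^T(\dot\ell^2+K\ell^{-\beta})\,dr=V(T)+O(1),\qquad\frac{(2+\beta)K}4\int_1^T\ell^{-\beta}dr=V(T)+O(1).
\end{equation}
Furthermore, for every $A\in H^1((0,T);\R^d)$ with $A_0=0$,
\begin{equation}\label{identity}
\int_0^T|\dot A|^2dr=\int_0^T\Big(\ell^2|\dot Y|^2+\frac{\beta K}2\ell^{-\beta}|Y|^2\Big)dr+\ell(T)\dot\ell(T)|Y_T|^2.
\end{equation}
\end{lem}
\begin{proof}
For $\beta=2$, the first two claims are explicit. Let $\beta<2$. The ratio $\ell_1(r)/r^\al$ has a positive limit at $0$, so the bounds on $\ell$ follow by scaling. We have $\dot\ell^2=K(\ell^{-\beta}-L^{-\beta})$, and $\ell\dot\ell$ vanishes at both endpoints. Multiplying \eqref{kepler} by $\ell$ and integrating, we get
\[
\frac{\beta K}2\int_0^T\ell^{-\beta}=\int_0^T\dot\ell^2=K\int_0^T\ell^{-\beta}-KTL^{-\beta}.
\]
Therefore both integrals in \eqref{ell cost}, if taken over $(0,T)$, are equal to $\frac{2+\beta}{2(2-\beta)}KTL^{-\beta}=V(T)$. The contribution of $(0,1)$ is bounded, because $\dot\ell^2\le K\ell^{-\beta}$ and $\al\beta<1$.

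For \eqref{identity}, we expand $\dot A=\ell\dot Y+\dot\ell Y$ to obtain
\[
|\dot A|^2=\ell^2|\dot Y|^2-\ell\ddot\ell|Y|^2+\frac d{dr}\big(\ell\dot\ell|Y|^2\big).
\]
By concavity, $0\le\ell\dot\ell|Y_r|^2\le|A_r|^2/r\le\int_0^r|\dot A|^2$, so there is no boundary term at $r=0$.
\end{proof}

Adding the interaction energy to \eqref{identity} leads to the following functionals on probability measures:
\[
\cF^\ell(\mu)=I^\ell(\mu)+\frac{\beta K}2\int|y|^2d\mu,\qquad\cF(\mu)=gI_\infty(\mu)+\frac{\beta K}2\int|y|^2d\mu.
\]

\begin{rem}\label{rem:lyap}
If $\gamma=g\gamma_\infty$, then \eqref{identity} says that, up to the boundary term, $2\cJ_T(A)$ is the integral of
\[
\ell^{-\beta}\big(\ell^{2+\beta}E|\dot Y_r|^2+\cF(\law Y_r)\big).
\]
When $\ell$ is a multiple of $r^\al$, the first term in parentheses is a multiple of the kinetic energy in the time variable $\log r$. For a local coupling, the difference of the two terms is, up to normalization and an additive constant, the Lyapunov functional of \cite[Sec. 3.2]{Munoz}.
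\end{rem}

\begin{lem}\label{lem:profile}
The functional $\cF$ has a unique minimizer $M$, which is also the minimizer in \eqref{constants}, and $\cF(M)=(1+\beta/2)K$. Moreover:
\begin{enumerate}
\item There are probability densities $M_\eta\in C_c^\infty(\R^d)$ with $\int|y|^2M_\eta=1$ and $I_\infty(M_\eta)\le(1+\eta)\Lambda$. They converge weakly to $M$ as $\eta\to0$.
\item $\liminf_{\ell\to\infty}\inf_\mu\cF^\ell(\mu)\ge(1+\beta/2)K$.
\end{enumerate}
\end{lem}
\begin{proof}
If $x=\int|y|^2d\mu$, then a dilation gives
\[
\cF(\mu)\ge K\Big(x^{-\beta/2}+\frac\beta2x\Big)\ge\Big(1+\frac\beta2\Big)K,
\]
and the second inequality is strict unless $x=1$. The lower bound is approached along minimizing sequences for $\Lambda$. Since $\cF$ has weakly compact sublevel sets, it has a minimizer. The spectral measure of $\gamma_\infty$ is a multiple of $|k|^{\beta-d}dk$, so $\cF$ is strictly convex where it is finite. Hence the minimizer is unique, and it is the limit of every minimizing sequence. To construct $M_\eta$, we convolve $M$ with a narrow Gaussian and multiply by a wide cutoff. Neither step increases $I_\infty$, by \eqref{I props} and because $\gamma_\infty\ge0$. We then restore the mass and the second moment by a factor and a dilation close to $1$.

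For the last claim, let $\ell_j\to\infty$, with $\cF^{\ell_j}(\mu_j)$ bounded. Along a subsequence, $\mu_j\to\mu$ weakly. For each $\vep>0$, the nonnegative functions $\mu_j*\tilde\mu_j*p_{2\vep}$ converge locally uniformly. By \eqref{vague} and \eqref{I props},
\[
\liminf_jI^{\ell_j}(\mu_j)\ge\liminf_jI^{\ell_j}(\mu_j*p_\vep)\ge gI_\infty(\mu*p_\vep).
\]
Letting $\vep\to0$, we conclude that $\liminf_j\cF^{\ell_j}(\mu_j)\ge\cF(\mu)$.
\end{proof}

\begin{rem}\label{rem:profile}
If $\gamma_\infty=\delta_0$, then $M$ is the Barenblatt profile $c(R^2-|y|^2)_+$, with $R^2=(d+4)/d$. Indeed, any probability density $\mu$ with second moment $1$ satisfies
\[
\int\mu^2-\int M^2\ge2\int M(\mu-M)\ge2c\int(R^2-|y|^2)(\mu-M)=0.
\]
This gives $\Lambda=3/(5\sqrt5)$ for $d=1$, where also $b=\pi/2$, and $\Lambda=4/(9\pi)$ for $d=2$. For Riesz kernels with $d-2<\beta<d$, the profile is a multiple of $(R^2-|y|^2)_+^{1-(d-\beta)/2}$ for a suitable $R$, as for the porous medium equation with fractional pressure \cite{BIK,CV}. We will not use this last fact.
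\end{rem}

\subsection{The range $\beta\in(0,2]$}
\begin{proof}[Proof of Proposition \ref{prop:game} for $\beta\le2$]
Fix $\eta\in(0,1)$. By Lemmas \ref{lem:rescale} and \ref{lem:profile}, there is $r_0\ge1$, independent of $T$, such that $\cF^{\ell(r)}\ge(1-\eta)(1+\beta/2)K$ for $r\in[r_0,T]$. Let $Q$ have finite entropy, decompose it as in \eqref{follmer}, and let $\mu_r$ be the law of $X_r/\ell(r)$. We have
\[
E|A_r|^2\ge(1-\eta)E|X_r|^2-\eta^{-1}d\nu r.
\]
Dropping nonnegative terms in \eqref{identity}, we find
\[
2\nu H(Q|P^\nu)+\int_0^TI(Q_r)\,dr\ge(1-\eta)\int_{r_0}^T\ell^{-\beta}\cF^{\ell}(\mu_r)\,dr-\frac{C\nu}\eta\int_1^Tr\ell^{-2-\beta}dr.
\]
Since $\al(2+\beta)=2$, the last integral is at most $C\log T$. Thus \eqref{ell cost} yields
\[
\cV(T,\nu)\ge(1-\eta)^2V(T)-C_\eta(1+\nu\log T).
\]
As $V(T)\ge c\log T$, this proves the first claim.

For the second, fix $\theta\in(1/2,1/\beta_0)$. Define $\ell^\sharp(r)$ to be $\ell(1)r^\theta$ on $[0,1]$, $\ell(r)$ on $[1,T]$, and $\ell(T)$ on $[T,\infty)$. Let $\delta=\eta$, and let $\bar\ell$ be the $\delta$-polygonal interpolant of $\ell^\sharp$. Interpolation does not increase the Dirichlet integral. Also, $\ell^\sharp$ is nondecreasing and $\ell^\sharp(r)/r$ is nonincreasing, so that $\bar\ell/\ell^\sharp$ lies between $(1+\eta)^{-1}$ and $1+\eta$. We take
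\begin{equation}\label{competitor}
A_r=\bar\ell(r)\,\Xi,\qquad\law\Xi=M_\eta.
\end{equation}
Since $\theta>1/2$, we have $E\int_0^T|\dot A|^2\le C+\int_1^T\dot\ell^2$. By \eqref{vague}, $I^{\rho}(M_\eta)\to gI_\infty(M_\eta)$ as $\rho\to\infty$. Hence there is $r_1\geq1$, independent of $T$, such that
\[
I(\law A_r)\le(1+C\eta)K\ell(r)^{-\beta},\qquad r\in[r_1,T].
\]
Because $M_\eta\le C_\eta p_1$ and $\gamma\ge0$, we also have $I(\law A_r)\le C_\eta I(p_{\bar\ell(r)^2})$. By \eqref{gauss energy} and $\theta\beta_0<1$, the interval $(0,r_1)$ contributes at most $C_\eta$. We conclude from \eqref{ell cost} that $\cJ_T(A)\le(1+C\eta)V(T)+C_\eta$. This suffices, since $V(T)\to\infty$.
\end{proof}

\subsection{The range $\beta\in(2,\infty)$}
\begin{proof}[Proof of Proposition \ref{prop:game} for $\beta>2$]
Choose $1/\beta<\theta'<1/2<\theta<1/\beta_0$, and set $h(r)=\min(r^\theta,r^{\theta'})$. By \eqref{gauss energy},
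\begin{equation}\label{h finite}
\int_0^\infty\big(\dot h^2+I(p_{\vep^2h^2})\big)dr<\infty\qquad\text{for every }\vep>0.
\end{equation}
Taking $A=h\Xi$, with $\Xi$ a standard Gaussian vector, we see that $V_\infty<\infty$. If $\cJ_\infty(A)\le1$, then $E|A_r|^2\le2$ on $[0,1]$, and so $I(\law A_r)\ge c$ there. Hence $V_\infty>0$.

Let $T_j\to\infty$ and $\nu_j\to0$, and let $Q^j$ be competitors in \eqref{value} with bounded cost. Write $X^j=A^j+\sqrt{\nu_j}B$ as in \eqref{follmer}, and extend $A^j$ by a constant after $T_j$. The bound on the kinetic energy makes the laws of $A^j$ tight for locally uniform convergence. Along a subsequence, $A^j\to A$ in law, and then $Q^j_r\to\law A_r$ for each $r$. By lower semicontinuity and Fatou's lemma, the lower limit of the costs is at least $\cJ_\infty(A)\ge V_\infty$. This is the first claim.

For the second, let $\cJ_\infty(A^0)<(1+\eta)V_\infty$, and set $A^1=A^0+\vep h\Xi$, with $\Xi$ independent of $A^0$. By \eqref{I props} and \eqref{h finite}, $\cJ_\infty(A^1)<(1+\eta)V_\infty$ for small $\vep$. Let $A=\bar A^0+\vep\bar h\Xi$ be the $\delta$-polygonal interpolant of $A^1$. Its kinetic energy is no larger than that of $A^1$. Since $\bar h\ge h/2$,
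\[
I(\law A_r)=I\big(\law\bar A^0_r*p_{\vep^2\bar h^2}\big)\le I(p_{\vep^2h^2/4}),
\]
and the left hand side tends to $I(\law A^1_r)$ as $\delta\to0$. By \eqref{h finite} and dominated convergence, $\cJ_\infty(A)\le(1+\eta)V_\infty$ for small $\delta$.
\end{proof}

\section{Estimates for the negative moments}\label{sec:estimates}
In this section and the next, the initial condition is \eqref{flat}. We bound $\log\EE Z^{-n}$ from above by the cost of any polygonal path, and from below by the value \eqref{value}.

\subsection{Partition functions on short time intervals}
Consider mollified noise. For $0\le u<v\le t$, let
\[
Z_{u,v}(x,y)=E\exp\Big(W(\mathbf 1_{[u,v]}\delta_B)-\frac{v-u}2\gamma(0)\Big),
\]
where now $B$ is a Brownian bridge from $(u,x)$ to $(v,y)$. This variable has mean one. For $u<\sigma<v$, the ratio
\begin{equation}\label{ratio}
R_{u,\sigma,v}(x,z,y)=\frac{Z_{u,\sigma}(x,z)Z_{\sigma,v}(z,y)}{Z_{u,v}(x,y)}
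\end{equation}
is the density at time $\sigma$ of the point-to-point polymer, relative to that of the bridge.

\begin{lem}[Weak disorder on short intervals]\label{lem:short}
For every $\eta>0$ there is $\tau>0$, independent of the mollification, such that, if $v-u\le\tau$, then for all $\sigma,x,y,z$,
\[
\EE\log Z_{u,v}(x,y)\ge-1,\qquad\EE\big(R_{u,\sigma,v}(x,z,y)-1\big)^2\le\eta^2.
\]
\end{lem}
\begin{proof}
Let $w=v-u$. For $k\in\{2,3,4\}$, we have
\[
\EE Z_{u,v}(x,y)^k=E\exp\Big(\sum_{i<j\le k}\int_u^v\gamma(B^i_\sigma-B^j_\sigma)\,d\sigma\Big),
\]
with independent bridges $B^i$. Each difference has the law of $\sqrt2B^\circ$, where $B^\circ$ is a bridge from $0$ to $0$ of duration $w$. By H\"older's inequality and time reversal,
\[
1\le\EE Z_{u,v}(x,y)^k\le E\exp\Big(12\int_0^{w/2}\gamma(\sqrt2B^\circ_\sigma)\,d\sigma\Big).
\]
On $[0,w/2]$, the law of $B^\circ$ has density at most $2^{d/2}$ with respect to that of a Brownian motion $B$. Moreover, $\sup_xE\int_0^\tau\gamma(x+\sqrt2B_\sigma)\,d\sigma\le\kappa(\tau)$, as one sees by Fourier transform. Expanding the exponential and using the Markov property (Khasminskii's lemma), we get
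\[
0\le\EE Z_{u,v}(x,y)^k-1\le2^{d/2}\sum_{j\ge1}(12\kappa(\tau))^j.
\]
Hence $\EE(Z_{u,v}(x,y)-1)^4\to0$ as $\tau\to0$, uniformly in all the parameters.

Next, $\log Z_{u,v}(x,y)$ is a convex random variable. Indeed, let $(e_i)$ be an orthonormal basis of $\cH$, and write $G_i=W(e_i)$ and $c_i=\langle e_i,\mathbf 1_{[u,v]}\delta_B\rangle$. Then
\begin{equation}\label{finite dim}
\EE\big[Z_{u,v}(x,y)\,\big|\,G_1,\dots,G_k\big]=E\exp\sum_{i\le k}\Big(c_iG_i-\frac{c_i^2}2\Big)
\end{equation}
is a log-convex function of $(G_1,\dots,G_k)$, and it converges almost surely to $Z_{u,v}(x,y)$. For a fixed mollification, Jensen's inequality bounds each of its positive and negative moments, uniformly in $k,x,y$. Thus the logarithms converge in $L^2(\PP)$.

For small $\tau$, the second part of Lemma \ref{lem:convex} now bounds $\EE Z_{u,v}(x,y)^{-4}$ by a universal constant. It follows that $\EE\log Z_{u,v}\ge\EE[(Z_{u,v}-1)/Z_{u,v}]\ge-1$ if $\tau$ is small. The two factors in the numerator of \eqref{ratio} are independent, so their product tends to $1$ in $L^4(\PP)$. The second claim follows from H\"older's inequality.
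\end{proof}

\subsection{The upper bound}
The next estimate contains a linear term $W(f)$, which is needed only for Theorem \ref{thm:shape}.

\begin{prop}[Upper bound by the cost of a polygonal path]\label{prop:upper}
Let $\eta$ and $\tau$ be as in Lemma \ref{lem:short}, and let $0=\sigma_0<\dots<\sigma_N=t$ be a partition with mesh at most $\tau$. Let $A$ be a random path with $A_0=0$, affine on each $[\sigma_{j-1},\sigma_j]$. Set
\[
\cK=\frac12E\int_0^t|\dot A_\sigma|^2d\sigma,\qquad m_\sigma=\law A_\sigma*p_\sigma.
\]
Then, for every $n>0$ and $f\in C_c^\infty((0,t)\times\R^d)$,
\begin{equation}\label{upper}
\log\EE\big[Z^{-n}e^{W(f)}\big]\le n(\cK+N)+\frac12\big(\|nm-f\|+\eta n\|m\|+2\big)^2.
\end{equation}
The same bound holds for every mollified noise.
\end{prop}
\begin{proof}
Note that $\|m\|^2\le\kappa(t)<\infty$. Mollification decreases the norms in \eqref{upper}. By \eqref{approx} and Fatou's lemma, we may therefore assume that the noise is mollified.

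Conditioning \eqref{FK} on the positions at the times $\sigma_j$ gives $Z=E\prod_jZ_{\sigma_{j-1},\sigma_j}(B_{\sigma_{j-1}},B_{\sigma_j})$. Let $B$ be independent of $A$, and put $X=A+B$. For each fixed $A$, the Cameron--Martin formula gives
\[
Z=E_B\Big[e^{-\int_0^t\dot A\cdot dB-\frac12\int_0^t|\dot A|^2}\prod_{j=1}^NZ_{\sigma_{j-1},\sigma_j}(X_{\sigma_{j-1}},X_{\sigma_j})\Big].
\]
We apply Jensen's inequality and then average over $A$. This yields
\begin{equation}\label{jensen}
\log Z\ge-\cK+F,\qquad F=\sum_{j=1}^NE\log Z_{\sigma_{j-1},\sigma_j}(X_{\sigma_{j-1}},X_{\sigma_j}).
\end{equation}
By Lemma \ref{lem:short}, $\EE F\ge-N$. The approximation \eqref{finite dim} shows that $F$ is convex, and so is $nF-W(f)$.

We now estimate the variance. The Malliavin derivative of $\log Z_{u,v}(x,y)$ is the average of $\mathbf 1_{[u,v]}\delta_B$ under the point-to-point polymer measure. At time $\sigma\in(u,v)$, this is the marginal of the bridge multiplied by \eqref{ratio}. Since $A$ is affine between the times $\sigma_j$, the path $X$ is, conditionally on its values at those times, a concatenation of Brownian bridges. Therefore, for $\sigma\in(\sigma_{j-1},\sigma_j)$,
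\[
(DF)_\sigma=E\big[R_\sigma(X)\,\delta_{X_\sigma}\big],\qquad R_\sigma(X)=R_{\sigma_{j-1},\sigma,\sigma_j}(X_{\sigma_{j-1}},X_\sigma,X_{\sigma_j}).
\]
On the other hand, $m_\sigma=E\delta_{X_\sigma}$. Let $X'$ be an independent copy of $X$. Using $\gamma\ge0$, the Cauchy--Schwarz inequality, and Lemma \ref{lem:short}, we obtain
\[
\EE\|DF-m\|^2=\int_0^tE\Big[\gamma(X_\sigma-X'_\sigma)\,\EE\big[(R_\sigma(X)-1)(R_\sigma(X')-1)\big]\Big]d\sigma\le\eta^2\|m\|^2.
\]
The Gaussian Poincar\'e inequality then gives
\[
\Var(nF-W(f))\le\EE\|nDF-f\|^2\le\big(\|nm-f\|+\eta n\|m\|\big)^2.
\]
We conclude by \eqref{jensen} and the first part of Lemma \ref{lem:convex}, applied to $nF-W(f)$.
\end{proof}

Taking $A=0$ and $f=0$ shows that every negative moment of $Z_\vep$ is bounded uniformly in $\vep$. By \eqref{approx}, it follows that $Z>0$ almost surely, and
\begin{equation}\label{neg conv}
\EE Z_\vep^{-n}\to\EE Z^{-n}\quad\text{as }\vep\to0,\text{ for every }n>0.
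\end{equation}

\subsection{The lower bound}
For the opposite inequality, we shift the noise by the equilibrium density of the game.

\begin{prop}[Lower bound by the value of the game]\label{prop:lower}
For all $n,t>0$,
\begin{equation}\label{lower}
\log\EE Z^{-n}\ge n\inf_Q\Big\{H(Q|P)+\frac n2\int_0^tI(Q_\sigma)\,d\sigma\Big\}=n^{3/2}\,\cV(t\sqrt n,n^{-1/2}).
\end{equation}
\end{prop}
\begin{proof}
The equality is the change of time $r=\sqrt n\,\sigma$. Let $J(Q)$ be the expression in braces. It is lower semicontinuous, and the entropy has compact sublevel sets, so there is a minimizer $Q^*$.

Assume first that the noise is mollified. Write $m^Q=\int\delta_B\,dQ(B)\in\cH$ and $m^*=m^{Q^*}$, so that $J(Q)=H(Q|P)+\frac n2\|m^Q\|^2$. We compare $Q^*$ with $(1-\theta)Q^*+\theta Q$, use the convexity of the entropy, and let $\theta\to0$. This gives
\[
H(Q|P)+n\langle m^*,m^Q\rangle\ge H(Q^*|P)+n\|m^*\|^2\qquad\text{for every }Q.
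\]
By the Gibbs variational principle, the infimum of the left hand side is $-\log Ee^{-\langle k,\delta_B\rangle}$, where $k=nm^*$. Let $Z^{(k)}$ be given by \eqref{FK} with $W(\delta_B)$ replaced by $W(\delta_B)-\langle k,\delta_B\rangle$. Then $\EE Z^{(k)}=Ee^{-\langle k,\delta_B\rangle}$. The Cameron--Martin formula and two applications of Jensen's inequality yield
\[
\log\EE Z^{-n}=\log\EE\Big[(Z^{(k)})^{-n}e^{W(k)-\frac12\|k\|^2}\Big]\ge-n\log\EE Z^{(k)}-\frac12\|k\|^2\ge nJ(Q^*).
\]

Finally, the functionals $J_\vep$ of the mollified noises increase to $J$ as $\vep\downarrow0$. Their minimizers have entropy at most $J(P)<\infty$. Any limit point $Q$ of these minimizers satisfies $J_{\vep'}(Q)\le\lim_{\vep\to0}\min J_\vep$ for every $\vep'>0$. Hence $\min J_\vep\to\min J$, and \eqref{lower} follows from \eqref{neg conv}.
\end{proof}

\section{Asymptotic results for flat initial data}\label{sec:main}
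All the statements may be proved along an arbitrary sequence of parameters with $t\ge t_0$. We omit the index of the sequence, and write $T=t\sqrt n$ and $\Psi=\Psi(n,t)$.

\subsection{The negative moments}
\begin{proof}[Proof of Theorem \ref{thm:moments} for \eqref{flat}]
Since $V(T)\le C(1+T)$, the assumption $\Psi/(nt)\to\infty$ implies that $n\to\infty$ and $T\to\infty$. In particular, $\Psi\ge cn^{3/2}$. Propositions \ref{prop:game} and \ref{prop:lower} give $\log\EE Z^{-n}\ge(1-o(1))\Psi$.

For the upper bound, fix $\eta$, and let $A$ be the path from the second part of Proposition \ref{prop:game}. The path $\sigma\mapsto A_{\sqrt n\sigma}$ has vertices at the times $(1+\delta)^j/\sqrt n$. Let $\sigma_1$ be the last of these times that does not exceed $n^{-2/(2-\beta_0)}$, and replace the path on $[0,\sigma_1]$ by its chord. This does not increase the kinetic energy. After adding partition points to make the mesh at most $\tau$, we may apply Proposition \ref{prop:upper} with
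\[
N\le C_\eta(t+\log n),\qquad\text{so that}\qquad nN=o(\Psi).
\]
By \eqref{I props}, we have $I(m_\sigma)\le I(p_\sigma)$ on $(0,\sigma_1)$, and $I(m_\sigma)\le I(\law A_{\sqrt n\sigma})$ on $(\sigma_1,t)$. Since $n\kappa(\sigma_1)\le C$, we get
\[
n\cK+\frac{n^2}2\|m\|^2\le n^{3/2}\cJ_T(A)+Cn\le(1+C\eta+o(1))\Psi.
\]
We now let $\eta\to0$ along the sequence, slowly enough that $nN=o(\Psi)$ and $n\cK+\frac12n^2\|m\|^2\le(1+o(1))\Psi$. Expanding the square in \eqref{upper}, we find that, whenever $\|f\|^2=O(\Psi)$,
\begin{equation}\label{joint}
\log\EE\big[Z^{-n}e^{W(f)}\big]\le(1+o(1))\Psi-n\langle m,f\rangle+\frac12\|f\|^2.
\end{equation}
The choice $f=0$ completes the proof.
\end{proof}

\subsection{The lower tail}
\begin{proof}[Proof of Theorem \ref{thm:tail} for \eqref{flat}]
We use the usual G\"artner--Ellis argument. Let $q=1+\max(\al,1/2)$, and define $n$ by
\begin{equation}\label{n def}
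q\sqrt n\,V(t\sqrt n)=s,\qquad\text{that is,}\qquad q\Psi=ns.
\end{equation}
Then $\Psi/(nt)=s/(qt)\to\infty$, and $\Psi(\theta n,t)/\Psi(n,t)\to\theta^q$ for each $\theta>0$. Writing $\zeta=-s^{-1}\log Z$, we infer from Theorem \ref{thm:moments} that
\begin{equation}\label{mgf}
\frac1{ns}\log\EE e^{\theta ns\zeta}\to\frac{\theta^q}q,\qquad\theta>0.
\end{equation}
Chebyshev's inequality with $\theta=1$ gives $\limsup(ns)^{-1}\log\PP(\zeta\ge1)\le1/q-1$. Now fix $\theta>1$, and tilt $\PP$ by the normalized weight $e^{\theta ns\zeta}$. By \eqref{mgf} at parameters close to $\theta$ and Chebyshev's inequality, $\zeta\to\theta^{q-1}>1$ in probability under the tilted measures. Undoing the tilt, we get $\liminf(ns)^{-1}\log\PP(\zeta\ge1)\ge\theta^q/q-\theta^q$. Letting $\theta\downarrow1$, we arrive at
\begin{equation}\label{legendre}
-\log\PP(\log Z\le-s)\sim\Big(1-\frac1q\Big)ns=ns-\Psi.
\end{equation}

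It remains to solve \eqref{n def}. If $\beta<2$, then $1-1/q=2/(4+\beta)$, and
\[
n=\Big(\frac{s}{qat^{2\al-1}}\Big)^{1/\al}=\Big(\frac{4-2\beta}{4+\beta}\Big)^{1+\frac\beta2}\frac{s^{1+\beta/2}}{Kb^\beta t^{1-\beta/2}}.
\]
If $\beta\ge2$, then $1-1/q=1/3$. For $\beta=2$, \eqref{n def} reads $\frac34\sqrt K\,T\log T=st$. Thus $\log T\sim\log(st)$, and $n\sim16s^2/(9K\log^2(st))$. For $\beta>2$, we have $n=4s^2/(9V_\infty^2)$. In each case, \eqref{legendre} becomes \eqref{tail result}.
\end{proof}

\subsection{The optimal fluctuation}
\begin{proof}[Proof of Theorem \ref{thm:shape}]
Define $n$ by \eqref{n def}, and let $m$ be as in \eqref{joint}. Then $\lambda=T^\al$, and
\[
\omega:=\frac\Psi a=\frac{n\lambda^2}t=n^2t\lambda^{-\beta}.
\]
Set $f(\sigma,x)=n\lambda^{-d}\vfi(\sigma/t,x/\lambda)$. Changing variables, we obtain $\|f\|^2\le C_\vfi\,\omega$, and
\[
W(f)=\omega\iint\xi^*\vfi,\qquad n\langle m,f\rangle=\omega\int_0^1E\big[(\gamma^\lambda*\vfi(\sigma,\cdot))(X_{t\sigma}/\lambda)\big]d\sigma,
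\]
where $X_{t\sigma}$ has law $m_{t\sigma}$. For fixed $\sigma\in(0,1)$, we eventually have $X_{t\sigma}=\bar\ell(T\sigma)\Xi+B_{t\sigma}$, by \eqref{competitor}. Here $\bar\ell(T\sigma)/\lambda\to\ell_1(\sigma)$ and $t/\lambda^2\to0$, while the law of $\Xi$ tends to $M$ by Lemma \ref{lem:profile}. By \eqref{vague}, the functions $\gamma^\lambda*\vfi(\sigma,\cdot)$ are uniformly bounded, and converge locally uniformly to $g\gamma_\infty*\vfi(\sigma,\cdot)$. It follows that
\[
\frac{n\langle m,f\rangle}\omega\to\iint U\vfi.
\]

Let $\theta>0$. We apply Chebyshev's inequality, and then \eqref{joint} with $\pm\theta f$ in place of $f$, to get
\[
\log\PP\Big(\log Z\le-s,\ \pm\iint(\xi^*+U)\vfi>\vep\Big)\le-ns+\Psi-\Big(\theta\vep-\frac12C_\vfi\theta^2-o(1)\Big)\omega.
\]
On the other hand, $\log\PP(\log Z\le-s)=-ns+\Psi+o(\omega)$ by \eqref{legendre}. For small $\theta$, the conditional probability is thus exponentially small in $\omega$, and $\omega\to\infty$.
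\end{proof}

\section{The narrow wedge problem}\label{sec:wedge}
We finally treat \eqref{wedge}. In this section, $Z$ denotes $Z(t,0)/p_t(0)$. The normalization does not affect the statements, since $|\log p_t(0)|\le Ct$ for $t\ge t_0$. Formula \eqref{FK} now holds with $P$ replaced by the law $P^\circ$ of the Brownian bridge from $(0,0)$ to $(t,0)$. The game becomes a planning problem, in which the population must return to the origin.

The results of Section \ref{sec:estimates} carry over with two changes. In Proposition \ref{prop:upper}, we require also that $A_t=0$, so that $A$ lies in the Cameron--Martin space of the bridge, and we set $m_\sigma=\law A_\sigma*p_{\sigma(t-\sigma)/t}$. In Proposition \ref{prop:lower}, the inequality holds with $P^\circ$ in place of $P$. The proofs are the same. What remains to be seen is that the round trip costs twice as much as a free evolution of half the duration.

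\begin{lem}\label{lem:halves}
Let $\vep\in(0,1)$ and $t'=(1-\vep)t/2$. Given a path measure $Q$ on $[0,t]$, let $Q^1$ and $Q^2$ be the laws under $Q$ of $(X_\sigma)_{\sigma\le t'}$ and $(X_{t-\sigma})_{\sigma\le t'}$. Then, with $P$ the Wiener measure on $[0,t']$,
\[
H(Q|P^\circ)\ge H(Q^1|P)+H(Q^2|P)-\frac d2\log\frac1\vep.
\]
\end{lem}
\begin{proof}
Under $P^\circ$, the joint law of the two pieces has density $p_{\vep t}(X_{t'}-X_{t-t'})/p_t(0)\le\vep^{-d/2}$ with respect to $P\otimes P$. The claim follows because relative entropy decreases under measurable maps, and is superadditive when the reference measure is a product.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:tail} and \ref{thm:moments} for \eqref{wedge}]
Since $I\ge0$, Lemma \ref{lem:halves} and Propositions \ref{prop:lower} and \ref{prop:game} give
\[
\log\EE Z^{-n}\ge2n^{3/2}\cV(t'\sqrt n,n^{-1/2})-C_\vep n\ge(2-o(1))\Psi(n,t').
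\]
Letting $\vep\to0$ and recalling \eqref{V def}, we obtain the lower bound $(2-o(1))\Psi(n,t/2)$.

For the upper bound, take the path and the partition constructed in Section \ref{sec:main} on $[0,t/2]$, and extend them to $[0,t]$ by reflection about $t/2$. On $[0,t/2]$, the variance of the bridge is at least $\sigma/2$, so $I(m_\sigma)\le I(p_{\sigma/2})$ on $(0,\sigma_1)$. The estimates of Section \ref{sec:main} therefore apply to each half, and they give $\log\EE Z^{-n}\le(2+o(1))\Psi(n,t/2)$. This proves Theorem \ref{thm:moments}.

Finally, $2\Psi(n,t/2)\sim\varrho\Psi(n,t)$, where $\varrho=2^{2-2\al}$ if $\beta<2$, and $\varrho=2$ if $\beta\ge2$. We repeat the proof of \eqref{legendre} with $\varrho V$ in place of $V$. Asymptotically, this multiplies the solution $n$ of \eqref{n def}, and hence the right hand side of \eqref{tail result}, by $\varrho^{-1/(q-1)}=2^{-\min(\beta,2)}$.
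\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} L. Bertini, N. Cancrini, {\it The stochastic heat equation: Feynman--Kac formula and intermittence}, J. Stat. Phys. 78 (1995), 1377--1401.
\bibitem{BIK} P. Biler, C. Imbert, G. Karch, {\it The nonlocal porous medium equation: Barenblatt profiles and other weak solutions}, Arch. Ration. Mech. Anal. 215 (2015), 497--529.
\bibitem{CC} M. Cafasso, T. Claeys, {\it A Riemann--Hilbert approach to the lower tail of the Kardar--Parisi--Zhang equation}, Comm. Pure Appl. Math. 75 (2022), 493--540.
\bibitem{CV} L. Caffarelli, J. L. V\'azquez, {\it Asymptotic behaviour of a porous medium equation with fractional diffusion}, Discrete Contin. Dyn. Syst. 29 (2011), 1393--1404.
\bibitem{CMP} P. Cardaliaguet, S. Munoz, A. Porretta, {\it Free boundary regularity and support propagation in mean field games and optimal transport}, arXiv:2308.00314, 2023.
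\bibitem{CH} L. Chen, J. Huang, {\it Comparison principle for stochastic heat equation on $\R^d$}, Ann. Probab. 47 (2019), 989--1035.
\bibitem{WKChen} W.-K. Chen, {\it A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses}, preprint, 2023.
\bibitem{XChen} X. Chen, {\it Spatial asymptotics for the parabolic Anderson models with generalized time-space Gaussian noise}, Ann. Probab. 44 (2016), 1535--1598.
\bibitem{CG1} I. Corwin, P. Ghosal, {\it Lower tail of the KPZ equation}, Duke Math. J. 169 (2020), 1329--1395.
\bibitem{CG2} I. Corwin, P. Ghosal, {\it KPZ equation tails for general initial data}, Electron. J. Probab. 25 (2020).
\bibitem{CGM} M. Cranston, D. Gauthier, T. S. Mountford, {\it On large deviations for the parabolic Anderson model}, Probab. Theory Related Fields 147 (2010), 349--378.
\bibitem{Dalang} R. C. Dalang, {\it Extending the martingale measure stochastic integral with applications to spatially homogeneous s.p.d.e.'s}, Electron. J. Probab. 4 (1999), no. 6.
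\bibitem{Ehrhard} A. Ehrhard, {\it Sym\'etrisation dans l'espace de Gauss}, Math. Scand. 53 (1983), 281--301.
\bibitem{Follmer} H. F\"ollmer, {\it Time reversal on Wiener space}, in Stochastic Processes: Mathematics and Physics, Lecture Notes in Math. 1158, Springer, 1986, pp. 119--129.
\bibitem{HHNT} Y. Hu, J. Huang, D. Nualart, S. Tindel, {\it Stochastic heat equations with general multiplicative Gaussian noises: H\"older continuity and intermittency}, Electron. J. Probab. 20 (2015), no. 55.
\bibitem{HL} Y. Hu, K. L\^e, {\it Asymptotics of the density of parabolic Anderson random fields}, Ann. Inst. Henri Poincar\'e Probab. Stat. 58 (2022), 105--133.
\bibitem{KMS} A. Kamenev, B. Meerson, P. V. Sasorov, {\it Short-time height distribution in the one-dimensional Kardar--Parisi--Zhang equation: starting from a parabola}, Phys. Rev. E 94 (2016), 032108.
\bibitem{KK08} I. V. Kolokolov, S. E. Korshunov, {\it Universal and nonuniversal tails of distribution functions in the directed polymer and Kardar--Parisi--Zhang problems}, Phys. Rev. B 78 (2008), 024206.
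\bibitem{KK09} I. V. Kolokolov, S. E. Korshunov, {\it Explicit solution of the optimal fluctuation problem for an elastic string in a random medium}, Phys. Rev. E 80 (2009), 031107.
\bibitem{LL} J.-M. Lasry, P.-L. Lions, {\it Mean field games}, Jpn. J. Math. 2 (2007), 229--260.
\bibitem{LT} Y. Lin, L.-C. Tsai, {\it Short time large deviations of the KPZ equation}, Comm. Math. Phys. 386 (2021), 359--393.
\bibitem{MKV} B. Meerson, E. Katzav, A. Vilenkin, {\it Large deviations of surface height in the Kardar--Parisi--Zhang equation}, Phys. Rev. Lett. 116 (2016), 070601.
\bibitem{MF} G. R. Moreno Flores, {\it On the (strict) positivity of solutions of the stochastic heat equation}, Ann. Probab. 42 (2014), 1635--1643.
\bibitem{Mueller} C. Mueller, {\it On the support of solutions to the heat equation with noise}, Stochastics Stochastics Rep. 37 (1991), 225--245.
\bibitem{MN} C. Mueller, D. Nualart, {\it Regularity of the density for the stochastic heat equation}, Electron. J. Probab. 13 (2008), 2248--2258.
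\bibitem{Munoz} S. Munoz, {\it Self-similar intermediate asymptotics for first-order mean field games}, arXiv:2404.02623, 2024.
\bibitem{PV} G. Paouris, P. Valettas, {\it A Gaussian small deviation inequality for convex functions}, Ann. Probab. 46 (2018), 1441--1454.
\bibitem{Tsai} L.-C. Tsai, {\it Exact lower-tail large deviations of the KPZ equation}, Duke Math. J. 171 (2022), 1879--1922.
\end{thebibliography}
\end{document}
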